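\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Os}{\mathcal{O}_*}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\app}{\mathrm{app}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The sharp exponent of enstrophy growth \\
in swirling Navier--Stokes flows between two cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponent of maximal enstrophy growth for unforced axisymmetric
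Navier--Stokes flows with swirl between two slip cylinders. If the initial energy and
enstrophy are at most $\E$, the enstrophy never exceeds $C\E^{7/4}(\log\E)^{3/4}$.
For suitable smooth data it reaches $\E^{7/4-o(1)}$ at a time $\E^{-1/2+o(1)}$.
The same growth occurs on the three-dimensional torus, in smooth flows whose speed stays
below $\E^{1/2}$. Thus the law $\E^{3/2}$, proved for the Burgers equation and observed
in Navier--Stokes computations, fails even in a class of globally regular flows.
\end{abstract}

\vspace{1cm}

A solution of the three-dimensional Navier--Stokes equations stays smooth while its
enstrophy is finite. This led Lu and Doering \cite{LD} to ask how fast enstrophy can grow.
Their computations indicated that the instantaneous estimate is sharp, and left open
how much growth is possible over a time interval.

For the viscous Burgers equation the answer is known. Ayala and Protas \cite{AP} found
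numerically that initial enstrophy $\E$ is amplified to order $\E^{3/2}$ in a time of order
$\E^{-1/2}$. Pelinovsky \cite{P} proved these rates for a class of odd data, and Albritton and
De Nitti \cite{AD} proved the upper bound for all data in $H^1$. Kang, Yun and Protas
\cite{KYP} solved the corresponding optimization problem numerically for the
Navier--Stokes equations in a periodic box and again found $\E^{3/2}$; see the survey
\cite{Protas}. Rigorous constructions of growth, such as \cite{JY,Luo,Palasek}, use other
normalizations and do not identify an exponent for this problem.

Without symmetry a finite exponent may not exist. Singularities driven by a smooth force
were constructed by OpenAI. A simplified proof is given in \cite{LR}, which also reports an
announcement of unforced blow-up by Alp\"oge and Buckmaster. We use neither result. We study
a classical family of flows that have vortex stretching and remain smooth, namely
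axisymmetric flows with swirl in a domain that excludes the axis \cite{Lady}.

Let $(r,\theta,x_3)$ be cylindrical coordinates, and let $\mathcal C$ be the domain
$0<r_-<r<r_+$, periodic in $x_3$. We consider
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\bu_t+\bu\cdot\nabla\bu+\nabla p=\Delta\bu,\quad \nabla\cdot\bu=0 & \text{in }\mathcal C,\\
\bu\cdot\mathbf n=0,\quad \curl\bu\times\mathbf n=0 & \text{on }\partial\mathcal C,
\end{array}\right.
\end{equation}
with $\bu|_{t=0}=\bu_0$. The energy and the enstrophy satisfy
\begin{equation}\label{energy}
K=\frac12\int|\bu|^2,\qquad E=\frac12\int|\curl\bu|^2,\qquad \frac{dK}{dt}=-2E .
\end{equation}
Since $\mathcal C$ carries irrotational flows, we measure the data by $K+E$, which is
equivalent to the squared $H^1$ norm. Put
$$
E_{\max}(\E):=\sup\{E(\bu(t)):\ t\ge0,\ \bu_0\text{ axisymmetric},\ K(\bu_0)+E(\bu_0)\le\E\}.
$$
Two-dimensional interpolation and Gronwall's inequality give a bound that is exponential
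in $\E$. The following theorem identifies the true exponent.

\begin{theorem}\label{main}
There is $C=C(\mathcal C)$ such that, for every $\beta>0$ and all sufficiently large $\E$,
\begin{equation}\label{bounds}
\E^{7/4-\beta}\le E_{\max}(\E)\le C\,\E^{7/4}(\log\E)^{3/4}.
\end{equation}
More precisely, there are smooth axisymmetric data with $K(\bu_0)+E(\bu_0)\le\E$ and a time
$T_*$ such that the solution is smooth on $[0,T_*]$ and
\begin{equation}\label{lower}
E(\bu(T_*))\ge\E^{7/4-\beta},\qquad \E^{-1/2}\le T_*\le\E^{-1/2+\beta},\qquad
\sup_{t\le T_*}\|\bu(t)\|_\infty\le\E^{1/2}.
\end{equation}
On the torus $\mathbb T^3$ there are also smooth mean-zero data with
$K(\bu_0)+E(\bu_0)\le\E$ whose unforced solution is smooth on $[0,T_*]$ and satisfies
\eqref{lower}.
\end{theorem}

The exponent has a simple meaning. If $R=\E^{1/2}$ is the Reynolds number, enstrophy
$\E^{3/2}$ corresponds to energy of order $\E$ at the scale $R^{-1/2}$, and enstrophy
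$\E^{7/4}$ to the same energy at the Kolmogorov scale $R^{-3/4}$. By \eqref{energy}, the
second state can last only for a fraction $R^{-1/2}$ of a turnover time. It must therefore be
created suddenly, and at the same moment throughout the flow.

Our solutions do this in three steps. A centrifugal instability creates a stack of radial
jets of thickness about $R^{-1/2}$. Exponentially small waves grow on these jets, and are
prepared so that they emerge at one prescribed time over a whole range of radii. Their
superposition then stirs the swirl chaotically down to the scale $R^{-3/4}$.

Several ingredients are known. The jets are analogues of the runaway modes of homogeneous
convection \cite{Calz}, and secondary instabilities of such modes were studied in \cite{GX}.
Our weak instability is a resonance of waves of opposite signature \cite{Cairns}. We use the
delay of instability in analytic systems \cite{Neish}, analytic energy estimates \cite{FT},
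and Grenier's expansion \cite{Grenier}. Chaotic advection by waves and by a slowly modulated
pendulum appears in \cite{dCM,EE}, and the stirring of one velocity component by the other two
in \cite{JY,Luo}. The upper bound uses the vorticity balance at slip walls, as was done for
convection in \cite{WD,CJTW}.

The theorem has limits. We do not remove the loss $\E^{-\beta}$, and the shape of our data
depends on $\E$. The upper bound covers neither the axis nor no-slip walls. The Reynolds
numbers in the construction are far beyond those of \cite{KYP}.

\medskip
We start with the upper bound, which is short. In the $(r,x_3)$ plane, with
$\Delta_2=\partial_r^2+\partial_3^2$ and $u=(u_r,u_3)$, the functions $\Gamma=ru_\theta$ and
$\xi=\omega_\theta/r$ satisfy
$$
\Gamma_t+u\cdot\nabla\Gamma=\Delta_2\Gamma-\frac1r\Gamma_r,\qquad
\xi_t+u\cdot\nabla\xi=\Delta_2\xi+\frac3r\xi_r+\frac{\partial_3(\Gamma^2)}{r^4},
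$$
with $\Gamma_r=\xi=0$ on the walls. By the local $H^1$ theory, $E\le C\E$ on $[0,c\E^{-2}]$, and
this interval contains a time $t_0$ with $\|\bu(t_0)\|_{H^2}^2\le C\E^3$. The planar inequality
$\|f\|_\infty\le C\|f\|_{H^1}\log^{1/2}(2+\|f\|_{H^2}/\|f\|_{H^1})$ of \cite{BG} and the maximum
principle give
$$
|\Gamma|\le B:=C(\E\log\E)^{1/2}\qquad\text{for }t\ge t_0 .
$$
Testing the second equation with $r\xi$ gives $\frac{d}{dt}\int r\xi^2\le CBE$. By
\eqref{energy} and the div--curl estimate,
\begin{equation}\label{meridional}
\|\nabla u(t)\|_2^2\le CB\E .
\end{equation}
Now test the first equation with $-\Delta_2\Gamma$. After integration by parts, the transport
term is at most $C\|\nabla u\|_2\|\nabla\Gamma\|_4^2\le CB\|\nabla u\|_2\|\Delta_2\Gamma\|_2$.
The quantity $Y=\|\nabla\Gamma\|_2^2$ is at most $C\E^{1/2}\|\Delta_2\Gamma\|_2$. Hence
$$
Y'+cY^2/\E\le CB^3\E,\qquad\text{so that}\qquad Y\le CB^{3/2}\E .
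$$
Together with \eqref{meridional}, this proves the upper bound in \eqref{bounds}.

\medskip
The rest of the paper proves \eqref{lower}. We first design a planar shear flow and a wave on
it (Lemmas \ref{lem-shear} and \ref{lem-wave}). We then realize them in a periodic version of
the axisymmetric equations (Lemmas \ref{lem-base}--\ref{lem-late}) and show that the swirl is
mixed (Lemma \ref{lem-pend} and Proposition \ref{prop-mix}). Finally we return to \eqref{NS}.

Everything depends on one large parameter $L$. Lemma \ref{lem-shear} defines a growth rate
$\gamma$, continuous in $L$, with $\log(1/\gamma)\asymp L$. We shall take
\begin{equation}\label{param}
w=\gamma^2,\qquad q=\lceil\gamma^{-3}\rceil,\qquad \delta\asymp\gamma^{p_1},\qquad
\lambda\asymp\delta^{-p_2}.
\end{equation}
We write $F=\Os(G)$ if $|F|\le\gamma^{-C}G$ for large $L$, with an absolute exponent $C$ that
is independent of $p_1$ and $p_2$. Ordinary constants may depend on $p_1$ and $p_2$. These
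constants, and powers of $L\asymp\log\lambda$, are absorbed by $\Os$. The integer $p_1$ is an
absolute constant, so large that each of the finitely many quantities $\Os(\delta^{1/4})$
below is $o(\gamma^3)$. The number $p_2\ge20$ will be chosen in terms of $\beta$.

Let $b$ be the multiple of $e^{-1/(1-z^2)}1_{|z|<1}$ with unit mass, and let $b_d(z)=b(z/d)/d$.
Fix a small absolute constant $\eta>0$ and put $m=(3L-2)/(2L-4)$. Let $U$ be the smooth, even,
$2L$-periodic function with $U(L-z)=-U(z)$ and
$$
U=\tfrac32\left(z-\tfrac13\right)\ \text{ on }[3w,1-\eta],\qquad
U''=\tfrac32\,b_w(z-2w)-m\,b_\eta(z-1)\ \text{ on }[0,L/2].
$$
We call $[0,3w]$ and $[L-3w,L]$ the end intervals. Vorticities and stream functions will
always be odd and $2L$-periodic in $z$. The Euler equation linearized at the flow $(U(z),0)$ is
$$
\zeta_s=\mathcal L\zeta:=-U\zeta_x+U''\Delta^{-1}\zeta_x .
$$
On the mode $e^{ikx}$, the operator $\mathcal L$ acts as $-ikM_k$, where $M_k=U+U''G_k$ and
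$G_k=(k^2-\partial_z^2)^{-1}$ with Dirichlet conditions on $[0,L]$. For $z\le z'$,
\begin{equation}\label{green}
G_k(z,z')=\frac{\sinh kz\,\sinh k(L-z')}{k\sinh kL}
\le\min\{z,L-z',|k|^{-1}\}\,e^{-|k|(z'-z)},
\end{equation}
and $|\partial_zG_k|\le1$ everywhere. We use the inner product
$$
\langle\zeta,\zeta'\rangle_\rho=\int_0^L\frac{\zeta\,\overline{\zeta'}}{\rho}\,dz,\qquad
\rho=|U''|+\gamma^4 ,
$$
and note that $\|\zeta\|_{L^1}\le C\|\zeta\|_\rho$. The first lemma says that $U$ is weakly
unstable, and that no wave number grows much faster than the ones we shall use.

\begin{lemma}\label{lem-shear}
There are $k_*\in(0.4,0.5)$ and $\gamma\asymp e^{-k_*L}$ with the following properties.

{\rm(i)} For $k\ge k_*-L^{-2}$ there is a linear functional $\alpha$ such that
$$
|\alpha(\zeta)|^2\le1.05\|\zeta\|_\rho^2,\qquad
\re\langle-ikM_k\zeta,\zeta\rangle_\rho\le\gamma|\alpha(\zeta)|^2+o(\gamma)\|\zeta\|^2_\rho .
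$$

{\rm(ii)} There are real symmetric operators $B_k=B_{-k}$, which vanish for $|k|\ge1$ and
satisfy $\|B_k\zeta\|_{H^1}=o(1)\|\zeta\|_\rho$, such that
$Q_k(\zeta,\zeta')=\langle\zeta,\zeta'\rangle_\rho+(B_k\zeta,\zeta')_{L^2}$ obeys
$$
\re Q_k(-ikM_k\zeta,\zeta)\le1.1\,\gamma\,Q_k(\zeta,\zeta)\qquad\text{for all }k\in\R .
$$

{\rm(iii)} For each $\theta\in[0.9,0.95]$ there is $k\in q^{-1}\Z$ with $k=k_*+\OO(\gamma)$ such
that $-ikM_k$ has an eigenvalue $\theta\gamma+\OO(\gamma^2)$. Its eigenfunction $\zeta$ is
supported in $\supp U''$ and can be normalized so that $-G_k\zeta(\frac13)=1$ and
$\|\zeta\|_\rho\le C$.
\end{lemma}

\begin{proof}
Let $I_-=[1-2\eta,1+2\eta]$, $I_+=L-I_-$ and $I=I_-\cup I_+$. Denote by $M$ and $M^\pm$ the
compressions of $M_k$ to $I$ and $I_\pm$. They do not depend on $w$. The reflection
$z\mapsto L-z$ conjugates $M^+$ to $-M^-$.

For $0\le k\le1$, the operator $M^-$ is, in $L^1$ and in $L^2$, an $\OO(\eta)$ perturbation of
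$\zeta\mapsto\zeta-mG_k(1,1)\,b_\eta(\cdot-1)\int\zeta$. Its spectrum therefore consists of a set
within $\OO(\eta)$ of $1$ and a simple real eigenvalue
$$
c(k)=1-\frac{3(1-e^{-2k})}{4k}+\OO(\eta).
$$
This expansion can be differentiated on $[\frac14,1]$. Thus $c$ has a unique zero
$k_*\in(0.4,0.5)$, and $|c(k)|\asymp|k-k_*|$. By \eqref{green}, the off-diagonal blocks of $M$
have rank one and norm $\OO(k/\sinh kL)$. For $k$ near $k_*$, projecting $M$ onto the two
simple eigenvectors of $M^-\oplus M^+$ gives the matrix
\begin{equation}\label{matrix}
\begin{pmatrix}c&-d\\ d&-c\end{pmatrix},\qquad
d(k)=\frac{m\sinh^2k}{k\sinh kL}\,(1+\OO(\eta)).
\end{equation}
We define $\gamma:=k_*d(k_*)$.

For (iii), consider $M_k$ on $L^1$ of the union of $I$ and the end intervals. All blocks of
$U''G_k$ that involve an end interval have norm $\OO(w)$, and $U=-\frac12+\OO(w)$ there.
For $k=k_*+\OO(\gamma)$, perturbation theory shows that the part of $M_k$ with spectrum near zero
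is given by \eqref{matrix} up to $\OO(\gamma^2)$. Choose $k$ with
$k\sqrt{d^2-c^2}=\theta\gamma$ and round it to $q^{-1}\Z$. The two components of the
eigenvector of \eqref{matrix} have equal modulus, so
$|G_k\zeta(\frac13)|\asymp\|\zeta\|_{L^1}$. The bound on $\|\zeta\|_\rho$ follows from the
eigenvalue equation, because $|U|\ge0.4$ on $\supp U''$.

For (i), let $\chi$ be a cutoff supported in $I$ and equal to one on $I\cap\supp U''$. Put
$f=\chi\zeta$ and $\varsigma=\pm1$ on $I_\pm$. For all $k\geq 0$,
\begin{equation}\label{form}
\re\langle-ikM_k\zeta,\zeta\rangle_\rho=k\im\int\frac{U''}{\rho}\,(G_k\zeta)\,\bar\zeta
=k\im(G_kf,\varsigma f)+\OO(\gamma^2\sqrt L)\|\zeta\|_\rho^2 .
\end{equation}
Indeed, replacing $U''/\rho$ by $\pm1$ on $I_\pm$ and on the end intervals, and discarding
parts of $\zeta$ where $U''=0$, changes each factor by at most
$C\|\gamma^4\zeta/\rho\|_{L^1}\le C\gamma^2\sqrt L\|\zeta\|_\rho$ in $L^1$. The interaction of an
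end interval with itself is real, and its interaction with the other intervals is $\OO(w)$ by
\eqref{green}. Now set
$$
\alpha_-=\int_{I_-}f\sinh kz,\qquad \alpha_+=\int_{I_+}f\sinh k(L-z),\qquad
\alpha=\frac{\alpha_-+i\alpha_+}{(2\gamma\sinh kL)^{1/2}} .
$$
The main term of \eqref{form} equals $2\im(\alpha_-\bar\alpha_+)/\sinh kL\le\gamma|\alpha|^2$.
By the Cauchy--Schwarz inequality,
$$
|\alpha|^2\le\frac{(m+o(1))\sinh^2(k+2\eta k)}{\gamma\sinh kL}\,\|\zeta\|_\rho^2 .
$$
The quotient decreases for $k\ge0.3$ and equals $1+\OO(\eta)$ at $k_*-L^{-2}$. This proves (i),
and also (ii) with $B_k=0$ in this range.

Let $0\le k<k_*-L^{-2}$, and let $G$ be the compression of $G_k$ to $I$. The operator
$T_\mu=(U-\mu)^{-1}G(M-\mu)^{-1}$ equals its transpose, so
$$
T_\mu M-M^tT_\mu=(U-\mu)^{-1}G-G(U-\mu)^{-1}.
$$
Put $B=\frac1{2\pi i}\oint T_\mu\,d\mu$. The contour consists of circles of radius $\frac18$ about
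$\pm1$ and of radius $|c|/2$ about $\pm c$. It is oriented clockwise about $1$ and $c$, and
counterclockwise about $-1$ and $-c$. Then $B$ is real and symmetric, and
$BM-M^tB=G\varsigma-\varsigma G$. Therefore
$$
\re(B(-ikM)f,f)=-k\im(Gf,\varsigma f),
$$
which cancels the main term of \eqref{form}. If the off-diagonal blocks of $G$ are deleted, the
integral defining $B$ vanishes: each diagonal block is $\OO(\mu^{-2})$ at infinity, and all its
singularities are encircled in the same direction. The resolvent identity thus gives
$\|B\|_{L^2\to H^1}\le Ck/(c^2\sinh kL)=o(1)$, uniformly in $k$. Since
$\chi M_k\zeta=Mf+\OO(\gamma^2\sqrt L)\|\zeta\|_\rho$ in $L^2$, part (ii) holds with $B_k=\chi B\chi$.
\end{proof}

We shall combine these modes so that their total amplitude imitates the function
$$
\Omega(T)^2,\qquad \Omega(T):=e^{0.45T}|\sin(T/40)| .
$$
Let $N=\lfloor\frac1{50}\log(1/\gamma)\rfloor$ and $\xi=e^{T/(20N)}$, so that
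$\sin^2(T/40)=\frac12-\frac14(\xi^{iN}+\xi^{-iN})$. The Taylor coefficients of this function at
$\xi=1$ are dominated by those of $(1-t)^{-N}$, and the $j$th of these is at most $2^{N+j}$.
Multiplying the Taylor polynomial of degree $N$ by $e^{0.9T}$, we obtain a real sum
$$
A(T)=\sum_{j=0}^NA_je^{\theta_jT},\qquad \theta_j=0.9+\frac{j}{20N},\qquad
\sum_j|A_j|\le2\cdot8^N,
$$
such that
\begin{equation}\label{muntz}
|A(T)|\le e^{0.85T}\ \text{ for }T\le0,\qquad
|A(T)-\Omega(T)^2|\le e^{-3N}\ \text{ for }|T|\le N/10 .
\end{equation}
The first bound follows from the majorant $\xi^{-N}$, and the second from $|\xi-1|\le1/190$.

The times that will matter are
$$
s_0=\delta^{-3},\qquad S=\delta^5\lambda,\qquad s_*=S-L^2/\gamma,\qquad s_1=S+N/(10\gamma).
$$
Let $k_j$, $\sigma_j$, $\zeta_j$ be the wave number, eigenvalue and eigenfunction of Lemma
\ref{lem-shear}(iii) for $\theta=\theta_j$. Put $\phi_j=-G_{k_j}\zeta_j$ and
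\begin{equation}\label{wave}
\psi^1=-\frac{2\gamma^2}{3k_*^2}\re\sum_{j=0}^NA_je^{\sigma_j(s-S)+ik_jx}\phi_j(z),\qquad
\eps(s)=\gamma^{1.95}e^{0.8\gamma(s-s_1)} .
\end{equation}
Since $8^Ne^{N/10}\le\gamma^{-0.044}$, the moduli of the coefficients of $\phi_j$ add up to at
most $\eps(s)$ for $s\le s_1$. For a stream function $\psi^n$ we write $\zeta^n=\Delta\psi^n$
and $u^n=(\psi^n_z,-\psi^n_x)$. Let $\ell=w$ on the end intervals and $\ell=1$ elsewhere.

\begin{lemma}\label{lem-wave}
There are smooth real $\psi^n$, $n\ge2$, of period $2\pi q$ in $x$, such that $\zeta^n$ is
supported in $\R\times\supp U''$ and
$$
\zeta^n_s=\mathcal L\zeta^n-\sum_{i=1}^{n-1}u^i\cdot\nabla\zeta^{n-i}.
$$
For $n\ge1$ and $s\le s_1$, with $\eps_n=\eps(\eps/\gamma)^{n-1}$, we have
$\|\zeta^n\|_{C^2}=\Os(\eps_n)$ and
$$
\|u^n\|_\infty+\|u_2^n/\ell\|_\infty+\big\|\sup_x|\nabla\zeta^n|\big\|_\rho
+\|\nabla u^n\|_{L^\infty(|z-1/3|\le1/4)}\le C_n\eps_n .
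$$
\end{lemma}

\begin{proof}
For $f$ supported in $\supp U''$, put $|f|_l=\sum_{j\le l}\|\ell^{j-1}\partial_z^jf\|_\rho$ and
$|f|_{-1}=\|f\|_\rho$. For bounded $k$, estimate \eqref{green} and the equation
$(G_kf)''=k^2G_kf-f$ give
$$
\|\ell^{j-1}\partial_z^jG_kf\|_\infty\le C|f|_{j-1},\qquad j\geq 0 .
$$
Also $\|\ell^j\partial_z^jU''\|_\rho\le C_j$, because $(b^{(j)})^2/b$ is integrable. Hence
$|U''G_kf|_l\le C|f|_{l-1}$, and the advection of a mode $f'$ by the velocity of a mode $f$ has
norm $|\cdot|_l$ at most $C|f|_l|f'|_{l+1}$. The eigenvalue equation gives $|\zeta_j|_l\le C_l$.

At order $n\ge2$ the source is a finite sum of terms $e^{\sigma s+ikx}f(z)$ with $|k|\le n$,
$\re\sigma\ge1.7\gamma$ and $\im\sigma=\OO(\gamma^2)$. By Lemma \ref{lem-shear}(ii), the equation
$(\sigma+ikM_k)\zeta=f$ has a solution with $\|\zeta\|_\rho\le C\|f\|_\rho/\gamma$. It satisfies
$$
\zeta=\frac{f-ikU''G_k\zeta}{\sigma+ikU},
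$$
and the modulus of the denominator is at least $c(\gamma+|k|)$ on $\supp U''$. Induction on $l$
gives $|\zeta|_l\le C_l|f|_l/\gamma$. Induction on $n$ then shows that the norms $|\cdot|_l$ of
all terms of $\zeta^n$ add up to at most $C_{n,l}\eps_n$. This implies the stated bounds.
\end{proof}

We now turn to the Navier--Stokes equations. By scaling, assume that $r_-<1<r_+$. In
\eqref{param}, choose $\lambda$ so that $2L/\lambda$ divides the axial period, and then $\delta$ so
that $\lambda\delta\in q\Z$. Until the last step we use the viscosity $\nu=\delta/\lambda^2$. The
swirl $V(r)=1/r-r/2$ solves the steady equations. Set
\begin{equation}\label{scaling}
\begin{gathered}
x=\lambda(r-1),\qquad z=\lambda x_3,\qquad s=s_0e^t,\qquad y=\frac{x}{\lambda\delta},\\
(u_r,u_3)=\frac s\lambda\,(u_1,u_2),\qquad u_\theta=V+\frac s\lambda\,v .
\end{gathered}
\end{equation}
From now on $u=(u_1,u_2)$ and $\nabla=(\partial_x,\partial_z)$. With $a=1/r$ and
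$\kappa=\delta/s$, the axisymmetric equations for $W=(\omega,v)$ become
\begin{equation}\label{model}
\left\{\begin{aligned}
\omega_s+u\cdot\nabla\omega&=\kappa\mathcal D\omega+s^{-1}\big[(2a^2-1)v_z-\omega\big]
+\lambda^{-1}a\,(u_1\omega+2vv_z),\\
v_s+u\cdot\nabla v&=\kappa\mathcal Dv+s^{-1}(u_1-v)-\lambda^{-1}a\,u_1v,
\end{aligned}\right.
\end{equation}
where
$$
\mathcal D=\Delta+\frac a\lambda\partial_x-\frac{a^2}{\lambda^2},\qquad
\mathcal D\psi=\omega,\qquad u=u[\omega]=\Big(\psi_z,\,-\psi_x-\frac a\lambda\psi\Big).
$$
We take $v$ even in $z$. On $[s_0,s_1]$ we shall often use
\begin{equation}\label{small}
\lambda^{-1}\le s^{-1}\le\delta^3,\qquad \lambda^{-1}\le\kappa\le\delta,\qquad
(\kappa s^2)^{-1}\le\delta^2 .
\end{equation}
The last inequality lets the viscosity absorb first-order terms whose coefficients are $\Os(1/s)$.

It is convenient to make \eqref{model} $2\pi$-periodic in $y$. For a fixed smooth periodic
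function $f(y)$, let $f^\sharp$ be its convolution with the multiple of $e^{-\cosh(y/\gamma)}$ of
unit mass. The Fourier coefficients of $f^\sharp$ are $\OO(e^{-\gamma|\xi|})$. If $f$ is affine on
an open interval, then $f^\sharp-f=\OO(e^{-\lambda})$, with all derivatives, on compact subintervals.
We replace $a=1/(1+\delta y)$ by $1/(1+\delta\iota^\sharp)$, where $\iota$ is periodic and
$\iota(y)=y$ for $|y|\le3$. Henceforth \eqref{model} means this system on the torus
$y\in\R/2\pi\Z$, $z\in\R/2L\Z$.

We also fix cutoffs $\chi_0,\chi_1$ with values in $[0,1]$. They equal one for $|y|\le0.3$ and
$|y|\le1$, and vanish for $|y|\ge0.4$ and $|y|\ge2$, respectively. Let $\tilde U$ be the Fourier
truncation of $U$ at frequency $\gamma^{-3}$. The difference $U-\tilde U$ and its derivatives are
smaller than any power of $\gamma$. The next lemma produces the jets. In it,
$D=-i(\partial_y,\partial_z)$, and norms are taken with respect to $dy\,dz$.

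\begin{lemma}\label{lem-base}
The solutions $\bar W$ and $\bar W^c$ of \eqref{model} with data $(\tilde U',\tilde U)$ and
$\chi_1^\sharp(\tilde U',\tilde U)$ at $s_0$ exist on $[s_0,s_1]$. Each differs from its data by
$\Os(\delta)$ in the norm $\|e^{\gamma^3\langle D\rangle/2}\cdot\|_{L^2}$.
\end{lemma}

\begin{proof}
Use the time $t=\log(s/s_0)\le\log\lambda$. The deviation $(\zeta,\vartheta)$ from the data solves
$$
\zeta_t=\vartheta_z-\zeta+\delta\Delta\zeta+F_1,\qquad
\vartheta_t=\partial_z\Delta^{-1}\zeta-\vartheta+\delta\Delta\vartheta+F_2 .
$$
Let $\vartheta_0$ be the mean of $\vartheta$ in $z$. Put $\tau=\gamma^3-\gamma^4t\geq\frac23\gamma^3$ and
$$
n_l=\big\|\langle D\rangle^le^{\tau\langle D\rangle}(\zeta,\nabla\vartheta,\vartheta_0)\big\|_{L^2}.
$$
The displayed linear part commutes with $D$. It is dissipative in these norms, because
$2(\vartheta_z,\zeta)\le\|\zeta\|^2+\|\nabla\vartheta\|^2$.

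The remainder $F$ contains the linear part applied to the data, which is $\Os(\delta)$. Every
other term carries one of the factors $a-1$, $1/\lambda$, $s/\lambda$ or $s/(\lambda\delta)$, and
each of these is $\Os(\delta)$. In particular,
$$
s\,u\cdot\nabla=\frac{s}{\lambda\delta}\big(\psi_z\partial_y-\psi_y\partial_z-\delta a\psi\,\partial_z\big).
$$
Apart from analytic coefficients, the terms of $F_1$ and $\nabla F_2$ have at most two factors.
Each factor contains at most one derivative $D$ of $\omega$, $v$, $\nabla v$, $\psi$ or
$\nabla\psi$. The operator $\mathcal D$ is inverted by a Neumann series about $\Delta$, since
$-\Delta\ge(\pi/L)^2$ on odd functions. The tame product inequality holds with the
submultiplicative weight $e^{\tau\langle D\rangle}$. As long as $n_3\le1$, it gives
$$
\frac12\frac d{dt}n_3^2\le-\gamma^4n_{7/2}^2+\Os(\delta)\,(1+n_{7/2})\,n_{7/2}\le\Os(\delta^2).
$$
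Thus $n_3=\Os(\delta)$. The same bound for Galerkin approximations gives existence.
\end{proof}

The local growth rates of waves on $\bar W$ may differ from $\sigma_j$ by $\Os(\delta)$. Over the
time $S$ this changes their amplitudes by exponentially large factors that depend on $y$. We
compensate for this by prescribing the logarithm of each amplitude at the final time.

Let $\Pi$ be the projection onto the $y$-frequencies $|\xi|\le\delta^2\lambda$, so that
$\|\partial_x\Pi\|\le\delta$. Put
$$
\Sigma_1=-\delta^2\lambda\,\Pi(1-\chi_0^\sharp),\qquad g=e^{\Sigma_1}.
$$
Then $0<g\le2$ and $|g_x|+|g_{xx}|=\Os(\delta)g$. Moreover, $g=1+\OO(\delta)$ for $|y|\le\frac14$
and $g\le e^{-\delta^2\lambda/2}$ for $|y|\ge\frac12$. We call a function \emph{polynomially
bounded} if each of its derivatives is bounded by some power of $\lambda$.

\begin{lemma}\label{lem-lin}
There is a smooth real $W^\lin$ on $[s_0,s_1]$, polynomially bounded at $s_0$, which solves the
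linearization of \eqref{model} at $\bar W$ up to a remainder $\OO(e^{-\delta^3\lambda})$ and satisfies
$$
\omega^\lin=g\zeta^1+\Os(\delta\eps g),\qquad v^\lin=\Os(\eps g),
$$
together with first spatial derivatives.
\end{lemma}

\begin{proof}
Fix one mode $(k,\sigma)=(k_j,\sigma_j)$. On pairs $Y=(\zeta,\vartheta)$ of odd and even $H^2$
functions of $z$, consider
$$
\mathcal AY=-ik\,(M_k\zeta,\ U\vartheta+U'G_k\zeta).
$$
It has a smooth eigenvector with eigenvalue $\sigma$ and first component $\zeta_j$. Each
derivative of this eigenvector is $\Os(1)$.

List $(\zeta,\zeta',\zeta'',\vartheta,\vartheta',\vartheta'')$ as $(Y_0,\dots,Y_5)$. For $l\ge1$,
$(\mathcal AY)_l+ikUY_l$ is bounded in $L^2$ by $\Os(1)$ times the norms of the earlier entries.
Therefore, in the Hilbert norm
$$
\|Y\|^2=\|Y_0\|_\rho^2+\sum_{l=1}^5\gamma^{Cl}\|Y_l\|_2^2
$$
with a large absolute $C$, Lemma \ref{lem-shear}(i) gives
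$\re\langle\mathcal AY,Y\rangle\le\gamma|\alpha(\zeta)|^2+o(\gamma)\|Y\|^2$. Let $\hat Y$ be the
normalized eigenvector. Then $|\alpha|^2\ge0.88$ at $\hat Y$, so $|\alpha|^2\le0.17$ at unit vectors
orthogonal to $\hat Y$. Hence
\begin{equation}\label{gap}
\re\langle(\mathcal A-\sigma)h,h\rangle\le-\tfrac12\gamma\|h\|^2\qquad\text{for }h\perp\hat Y .
\end{equation}

For scalar or vector functions of $y$ we use the norms
$$
\|f\|_s^2=\sum_\xi\langle\xi\rangle^2e^{2\tau(s)|\xi|}\|\hat f(\xi)\|^2,\qquad
\tau(s)=\frac{\gamma^3}8+\frac{\delta^{-1/2}s}{\lambda\delta}\le\frac{\gamma^3}4 .
$$
They satisfy a product inequality with an absolute constant. Notice that $\tau$ increases, and
that $\tau'|\xi|\le\delta^{1/2}$ on the range of $\Pi$. We seek the wave in the form
\begin{equation}\label{ansatz}
e^{ikx+\sigma(s-S)+\Sigma(s,y)}(\hat Y+h),\qquad h\perp\hat Y,\qquad h=\Pi h,\qquad\Sigma=\Pi\Sigma .
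\end{equation}
Put $p=\Sigma_x$ and $\mu=\Sigma_s$. Conjugation by the exponential replaces $\partial_x$ by
$\partial_x+ik+p$. If $\|p\|_s\le\delta^{1/2}$, the conjugate of $\mathcal D$ is inverted by a
Neumann series. By Lemma \ref{lem-base}, the conjugated linearized operator acts on the range of
$\Pi$ as
$$
\mathcal A[p]=\mathcal A+\kappa\partial_z^2+\mathcal B_1\partial_z+\mathcal B_0[p],\qquad
\|\mathcal B_1\|=\Os(1/s),\qquad\|\mathcal B_0[p]\|=\Os(\delta+\|p\|_s),
$$
and $\mathcal B_0$ is Lipschitz in $p$ with constant $\Os(1)$.

Given $p=\Pi p$ with $\sup_s\|p\|_s\le\delta^{1/2}$, solve the parabolic system
\begin{equation}\label{riccati}
h_s=\Pi\big[(\mathcal A[p]-\sigma-\mu)(\hat Y+h)\big],\qquad
\mu=\Pi\big\langle(\mathcal A[p]-\sigma)(\hat Y+h),\hat Y\big\rangle,
\end{equation}
with $h(s_0)=0$. It preserves $h\perp\hat Y$. Moving $z$-derivatives onto $\hat Y$ shows that
$\|\mu\|_s=\Os(\delta+\|p\|_s+\|h\|_s)$. In the energy estimate for $h$, the viscosity absorbs
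$\mathcal B_1\partial_zh$ by \eqref{small}, and the growth of $\tau$ costs at most
$\delta^{1/2}\|h\|_s^2$. So \eqref{gap} yields
$$
\frac12\frac d{ds}\|h\|_s^2\le-\frac\gamma4\|h\|_s^2+\Os(\delta+\|p\|_s)\|h\|_s+\Os(\|h\|_s^3).
$$
The solution therefore exists up to $s_1$, and $\|h\|_s+\|\mu\|_s=\Os(\delta+\sup\|p\|)$. The same
estimate for differences shows that $p\mapsto\mu$ is Lipschitz, with constant $\Os(1)$, in the
supremum norm in time.

It remains to solve
\begin{equation}\label{backward}
p(s)=\partial_x\Sigma_1-\int_s^{s_1}\partial_x\mu(s')\,ds' .
\end{equation}
For $f=\Pi f$ and $s'>s$, the increase of $\tau$ gives
$\|\partial_xf\|_s\le\min\{\delta,\delta^{1/2}/(s'-s)\}\|f\|_{s'}$. The integral of this factor is
$\OO(\delta^{1/2}\log\lambda)$. Also $\|\partial_x\Sigma_1\|_s=\Os(\delta)$. Hence \eqref{backward}
is a contraction, and at its fixed point $p$, $h$ and $\mu$ are $\Os(\delta)$.

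Set $\Sigma=\Sigma_1-\int_s^{s_1}\mu$, so that
$e^\Sigma=g\,(1+\Os(\delta)e^{\gamma(s_1-s)/100})$. The only error in \eqref{ansatz} comes from the
frequencies removed by $\Pi$ in \eqref{riccati}. Relative to the exponential factor it is
$\Os(e^{-\gamma^3\delta^2\lambda/8})$. We add the modes with the coefficients that reproduce
\eqref{wave} and take the real part. Since $\re\sigma_j\ge0.89\gamma$, the lemma follows.
\end{proof}

We can now construct the exact solution. Put
$$
W^\app=\bar W+W^\lin+\Big(\sum_{n=2}^{2p_1}g^n\zeta^n,\ 0\Big),
$$
and let $W$ solve \eqref{model} with $W(s_0)=W^\app(s_0)$. Let $\|\cdot\|_{\rm ul}$ be the supremum
of the $L^2$ norms over the strips $|x-x_0|\le1$. If $f$ is odd and polynomially bounded, then
splitting the Green function at a distance $\lambda^{-C}$ from its pole gives the usual
logarithmic estimates
\begin{equation}\label{log}
|u[f]|=\Os(\|f\|_{\rm ul}+\lambda^{-2}),\qquad
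|\nabla u[f]|=\Os\big(\|f\|_{\rm ul}+\|f\|_{L^\infty(\mathbb B)}+\lambda^{-2}\big).
\end{equation}
Here $\mathbb B$ is the disc of radius $\frac1{10}$ about the point of evaluation.

\begin{lemma}\label{lem-exact}
The solution $W$ exists on $[s_0,s_1]$ and is polynomially bounded. It satisfies
$|u|+|v|\le C$ and
$$
\|\omega-\omega^\app\|_{\rm ul}+\delta^{1/2}\|v-v^\app\|_{\rm ul}=\Os(\delta^{1/2}\eps^2).
$$
\end{lemma}

\begin{proof}
The residual of $W^\app$ is $\Os(\delta\eps^2)$ in the first equation of \eqref{model} and
$\Os(\eps^2)$ in the second. Indeed, Lemma \ref{lem-lin} removes the terms that are linear in
$W^\lin$, and $e^{-\delta^3\lambda}\le\delta\eps^2$. In the first equation, Lemma \ref{lem-wave}
removes the terms of orders $2,\dots,2p_1$ up to $\Os(\delta\eps^2)$. Here we use Lemma
\ref{lem-base}, \eqref{small} and $u[g^n\zeta^n]=g^nu^n+\Os(\delta\eps_n)$. The terms of higher
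order contain the additional factor $(\eps/\gamma)^{2p_1-1}\le\delta$.

Put $(\zeta,\vartheta)=W-W^\app$, and work on an interval on which $|u[\zeta]|\le\delta^{1/4}$.
There $|u|\le C$, and the maximum principle gives $|v|\le C$. Let $\varpi(x)$ be the
periodization of $\operatorname{sech}(\gamma^{p_0}(x-x_0))$. We take the absolute constant $p_0$
so large that commutators with $\varpi$ contribute only $o(\gamma)$ to the growth rate. Let $Q$ be
the form given on Fourier modes in $x$ by $Q_k$, and put
$$
\mathcal N=Q(\varpi\zeta,\varpi\zeta)+\delta\|\varpi\vartheta\|_2^2 .
$$
We estimate the contributions to $\frac12\mathcal N'$ in turn.

(a) The operator $\mathcal L$ contributes at most $1.1\gamma\mathcal N$.

(b) Transport by $\tilde u=u-(U,0)$ contributes, after integration by parts, at most
$$
C\big(\|\tilde u\|_\infty+\|\tilde u_2\rho'/\rho\|_\infty\big)\mathcal N+\Os(\delta)\mathcal N .
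$$
For the part of $Q$ containing $B_k$, we use that $B_k$ is localized to $I$, gains one
$z$-derivative, and vanishes for $|k|\geq1$. The explicit form of $b$ gives
$|\rho'|/\rho\le CL^2/\ell$. Since $\tilde u=\sum g^nu^n+\Os(\delta^{1/4})$, Lemma \ref{lem-wave}
bounds this contribution by $(CL^2\eps+\Os(\delta^{1/4}))\mathcal N$.

(c) In the term $u[\zeta]\cdot\nabla(\omega^\app-U')$, the gradient is
$\sum g^n\nabla\zeta^n+\Os(\delta)$. By \eqref{green},
$\sup_z\|\nabla\Delta^{-1}f\|_{L^2_x}^2\le CQ(f,f)$. So Lemma \ref{lem-wave} bounds this
contribution by $(C\eps+\Os(\delta))\mathcal N$.

(d) The viscous terms contribute at most
$-\gamma^C\kappa(\|\nabla(\varpi\zeta)\|_2^2+\delta\|\nabla(\varpi\vartheta)\|_2^2)+\Os(\delta)\mathcal N$.
They absorb the term $\OO(1/s)\vartheta_z$ in the equation for $\zeta$, at the cost
$\Os((\delta\kappa s^2)^{-1})\mathcal N=\Os(\delta)\mathcal N$.

(e) All remaining terms, including $u[\zeta]\cdot\nabla v^\app$, contribute
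$\Os(\delta^{1/2})\mathcal N$. The residuals contribute $\Os(\delta^{1/2}\eps^2)\mathcal N^{1/2}$.

Altogether,
$$
\tfrac12\mathcal N'\le1.2\gamma\mathcal N+\Os(\delta^{1/2}\eps^2)\mathcal N^{1/2}.
$$
Since $\eps^2$ grows at the rate $1.6\gamma$, we obtain $\mathcal N^{1/2}=\Os(\delta^{1/2}\eps^2)$,
uniformly in $x_0$. The drift is bounded and $\kappa\ge1/\lambda$, so parabolic smoothing on time
steps $\lambda^{-C}$ shows that $W$ is polynomially bounded. The proof of the first bound in
\eqref{log} needs only a polynomial bound on $f$ itself, so it applies to $\zeta$. It gives
$|u[\zeta]|=\Os(\delta^{1/2})$, which closes the continuity argument.
\end{proof}

To follow fluid particles we need control of the velocity gradient. It is available near
$z=\frac13$, because the vorticity of the shear flow is constant there.

\begin{lemma}\label{lem-late}
For $s\le s_*$ we have $W-\bar W=\OO(\lambda^{-2})$. For $s_*\le s\le s_1$ we have
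$\nabla u=\Os(1)$ and
$$
u=(U,0)+u^1+\OO(\gamma^{2.9})\qquad\text{in }C^1\big(|y|\le\tfrac14,\ |z-\tfrac13|\le\tfrac1{10}\big).
$$
\end{lemma}

\begin{proof}
For $s\le s_*$, the amplitude $\eps\le e^{-0.8L^2}$ is smaller than any power of $1/\lambda$. The
first claim follows from Lemma \ref{lem-exact} by interpolation.

For $s\ge s_*$, let $\omega^0$ solve the advection--diffusion equation with drift
$u-(\kappa a/\lambda,0)$, diffusivity $\kappa$ and data $\omega^0(s_*)=U'$. Then
$|\omega^0|\le\frac32$. The difference $f=\omega-\omega^0$ solves the same equation with the source
$\OO(1/s)\,\omega+\partial_zF$, where $F=\OO(1/s)$. For an even integer $l\asymp\log\lambda$, the
volume of the torus to the power $1/l$ is bounded, and the $L^l$ energy estimate gives
$$
\frac d{ds}\|f\|_l^2\le\frac Cs\,(\|f\|_l^2+1)+\frac{Cl}{\kappa s^2}.
$$
As $f(s_*)=\Os(\delta)$ and $s_1-s_*=\Os(1)$, we get $\|f\|_l=\Os(\delta)$. Since
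$|\nabla f|\le\lambda^C$, this implies $\|f\|_\infty=\Os(\delta)$. In particular $\omega$ is
bounded, and \eqref{log} gives $\nabla u=\Os(1)$.

We have $|u_2|\le C\gamma^{1.95}$. The comparison principle on the strip $|z-\frac13|\le\frac14$
therefore gives
$$
|\omega^0-\tfrac32|\le6\,e^{-1/(4\gamma)+\gamma^{0.9}(s-s_*)}\cosh\frac{z-1/3}{\gamma}.
$$
Hence $\omega=\frac32+\Os(\delta)$ for $|z-\frac13|\le\frac15$. So
$\omega-U'-\sum_{n=1}^{2p_1}g^n\zeta^n$ is $\Os(\delta)$ on this strip and $\Os(\delta^{1/2})$ in
$\|\cdot\|_{\rm ul}$. The last claim follows from \eqref{log} and $\eps_2\le\gamma^{2.9}$.
\end{proof}

Fix $x_0\in2\pi q\Z$ with $|x_0|\le\lambda\delta/5$, and introduce
$$
X=k_*(x-x_0),\qquad P=\frac{3k_*}{2\gamma}\Big(z-\frac13\Big),\qquad T=\gamma(s-S).
$$
Recall that $k_j=k_*+\OO(\gamma)$, $\sigma_j=\theta_j\gamma+\OO(\gamma^2)$ and $\phi_j(\frac13)=1$.
By \eqref{wave} and Lemma \ref{lem-late}, the particle paths satisfy
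\begin{equation}\label{pend}
\dot X=P+\OO(\gamma^{1/2}),\qquad \dot P=-A(T)\sin X+\OO(\gamma^{1/2})
\end{equation}
for $-L^2\le T\le N/10$. The errors are measured in $C^1$ on $|X|,|P|\le\gamma^{-1/4}$. In the
same region,
\begin{equation}\label{vinit}
v=\gamma P/k_*+\Os(\delta)\qquad\text{at }T=-L^2 .
\end{equation}
By \eqref{muntz}, system \eqref{pend} is a perturbation of the pendulum
\begin{equation}\label{ideal}
\dot X=P,\qquad\dot P=-\Omega(T)^2\sin X .
\end{equation}
The frequency $\Omega$ vanishes at $T_j=40\pi j$, with slope $\Lambda_j^2=e^{0.45T_j}/40$. Between
two zeros the pendulum twists the phase plane, and at each zero it deforms circles into ellipses.

\begin{lemma}\label{lem-pend}
There are area-preserving linear maps $\mathsf B_\pm:\R^2\to\mathbb C$ with the following
properties. The map $\mathsf B=\mathsf B_-\mathsf B_+^{-1}$ is not an isometry. In the coordinates
$Z=\mathsf B_-(\Lambda_j^{1/2}X,\Lambda_j^{-1/2}P)$ at the times $T_j$, the backward flow of
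\eqref{ideal} from $T_{j+1}$ to $T_j$ is
\begin{equation}\label{map}
Z\mapsto\mathsf B\big(e^{-i(\varphi_j+5\pi|Z|^2/2)}Z\big)+o(1)\qquad\text{as }j\to\infty,
\end{equation}
in $C^1$ on bounded sets, for some real $\varphi_j$. This holds uniformly for perturbations of
\eqref{ideal} of $C^1$ size at most $\Lambda_j^{-10}$ on $|X|,|P|\le\Lambda_j^2$, and the paths stay
in this region.
\end{lemma}

\begin{proof}
Put $t=\Lambda_j(T-T_j)$ and $\xi=\Lambda_j^{1/2}X$. On a fixed interval $|t|\le t_0$, the system
converges in $C^1$ to $\xi''+t^2\xi=0$. For $t>0$, the even and odd solutions of this equation are
multiples of
$$
\sqrt t\,J_{\mp1/4}(t^2/2)=\frac{2}{\sqrt{\pi t}}
\Big[\cos\Big(\frac{t^2}2\pm\frac\pi8-\frac\pi4\Big)+\OO(t^{-2})\Big].
$$
Define
$$
\mathsf B_\pm(\xi(0),\xi'(0))=\lim_{t\to\pm\infty}e^{\pm it^2/2}\big(|t|^{1/2}\xi+i|t|^{-1/2}\xi'\big).
$$
By reflection, $|\mathsf B_-(\xi,\xi')|=|\mathsf B_+(\xi,-\xi')|$. The vectors $\mathsf B_+(1,0)$ and
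$\mathsf B_+(0,1)$ make the angle $\pi/4$, so they are not orthogonal. Hence $|\mathsf B_-\cdot|$ and
$|\mathsf B_+\cdot|$ are different norms, and $\mathsf B$ is not an isometry.

On $[T_j+t_0/\Lambda_j,\,T_{j+1}-t_0/\Lambda_{j+1}]$, put $\varphi=\int_{T_j}^T\Omega$ and
$Y=e^{i\varphi}(\Omega^{1/2}X+i\Omega^{-1/2}P)$. For bounded $Y$,
$$
\dot Y=\frac{\dot\Omega}{2\Omega}e^{2i\varphi}\bar Y
+\frac i6e^{i\varphi}\big(\re e^{-i\varphi}Y\big)^3+\OO(\Omega^{-1}),
$$
and the last term also covers the perturbation. Write the cubic term as
$\frac i{16}|Y|^2Y+\sum_{l\ne0}e^{il\varphi}c_l(Y)$. Let $d$ be the distance from $T$ to the nearest
zero of $\Omega$, so that $\Omega\asymp\Lambda_j^2d$. The substitution
$$
\tilde Y=Y-\frac{\dot\Omega}{4i\Omega^2}e^{2i\varphi}\bar Y-\sum_{l\ne0}\frac{e^{il\varphi}}{il\Omega}c_l(Y)
$$
differs from the identity by $\OO(t_0^{-2})$. It gives
$d\tilde Y/dT=\frac i{16}|\tilde Y|^2\tilde Y+\OO(\Lambda_j^{-2}d^{-3})$ in $C^1$. The time
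integral of the error is $\OO(t_0^{-2})$, and the main term rotates $\tilde Y$ by
$\frac{40\pi}{16}|\tilde Y|^2+o(1)$. We obtain \eqref{map} by letting $j\to\infty$ and then
$t_0\to\infty$.
\end{proof}

Let $\|\cdot\|_{\rm av}$ denote the root mean square over the torus in $(x,z)$. The next
proposition is the source of the additional factor $\E^{1/4}$.

\begin{proposition}\label{prop-mix}
For large $L$ there is $s\in[s_*,s_1]$ with $\|\nabla v(s)\|_{\rm av}^2\ge S$.
\end{proposition}

\begin{proof}
For a large constant $\mathsf M$, write $Z=(2\mathsf MJ/5\pi)^{1/2}e^{i\varphi}$. The twist in
\eqref{map} is then $\varphi\mapsto\varphi-\varphi_j-\mathsf MJ$, and $\mathsf B$ multiplies $J$ by
$h(\varphi)=|\mathsf Be^{i\varphi}|^2$. Since $\mathsf B$ preserves area and is not an isometry, $h$
crosses the value $1$ inside a closed arc on which $h'\ne0$. Fix $d>0$ so small that, whenever
$|J-1|\le d$, the values of $Jh$ at the two ends of this arc lie on opposite sides of
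$[1-2d,1+2d]$.

Call a graph $\varphi=f(J)$ over $[1-d,1+d]$ \emph{admissible} if $f$ is Lipschitz with constant
$C_0$. After the twist, such a graph sweeps the chosen arc a number of times comparable to
$\mathsf M$. On each sweep the new coordinates satisfy $|dJ'/dJ|\asymp\mathsf M$ and
$|d\varphi'/dJ|\le C\mathsf M$. These bounds persist under small $C^1$ perturbations. So there are
absolute constants $C_0,c_0>0$ such that, for large $\mathsf M$ and $j\ge j_0(\mathsf M)$:
\begin{quote}
$(*)$ Every admissible curve at time $T_{j+1}$ contains at least $c_0\mathsf M$ disjoint arcs, each
of which the backward flow maps onto an admissible curve at time $T_j$, with
$c_0\mathsf M\le|dJ'/dJ|\le\mathsf M/c_0$.
\end{quote}
This holds for \eqref{ideal}. It also holds for \eqref{pend} when $j<n:=\lfloor N/(400\pi)\rfloor$,
because then $e^{-3N}+\gamma^{1/2}\ll\Lambda_j^{-10}$ and $\Lambda_j^2\le\gamma^{-1/4}$. Since
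$n\asymp\log\lambda$, we can fix $\mathsf M$, independent of $L$, with $(c_0\mathsf M)^{n/2}\ge\lambda$.

We next show that $v$ varies along admissible curves. For \eqref{ideal}, let $F_j(Z)$ be the limit
of $P$ as $T\to-\infty$ on the path that passes through $Z$ at time $T_j$. The map
$Z\mapsto(X-TP,P)$ preserves area and converges in $C^1_{\rm loc}$, so $F_j$ has no critical
points. Consequently the level sets of $F_{j_0}$ in the annulus $|J-1|\le d$ have uniformly bounded
length. If $F_{j_1}$ were constant on an admissible curve, then by $(*)$ one such level set would
contain $(c_0\mathsf M)^{j_1-j_0}$ disjoint admissible curves. This is impossible for a large fixed
$j_1$. Admissible curves form a compact set in the uniform norm, so there is $c_1>0$ with
$$
\int|F_{j_1}-\mu|\,dJ\ge c_1\qquad\text{on every admissible curve, for every }\mu\in\R .
$$
For \eqref{pend}, regard $P(-L^2)$ as a function of $Z$ at time $T_{j_1}$. It converges to
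$F_{j_1}$ as $L\to\infty$, uniformly on the annulus and in $x_0$. Indeed, the paths converge on
bounded time intervals, and $|\dot P|\le e^{0.85T}+C\gamma^{1/2}$ for $T\le0$. Along these paths
$|P|\le C$ and $|X|\le CL^2$, so \eqref{pend} applies.

Let $\tilde v$ be the function $v(s_*)$ transported by $u$, without diffusion, to the time $T_n$.
At this time consider a radial segment of the annulus. It is admissible. By $(*)$ it contains at
least $(c_0\mathsf M)^{n-j_1}$ disjoint intervals, each of length at most $1/\lambda$ in $J$, that are
mapped onto admissible curves at time $T_{j_1}$. By \eqref{vinit}, on each interval
$$
\int|\tilde v-\mu|\,dJ\ge c_1\gamma\,(c_0/\mathsf M)^{n-j_1}\qquad\text{for every }\mu\in\R .
$$
Take $\mu$ to be the mean of $v$ on the interval, apply the Poincar\'e inequality, and add. We get
$$
c_1\gamma\,c_0^{2n}\le\int_{1-d}^{1+d}\big(|\tilde v-v|+\lambda^{-1}|\partial_Jv|\big)\,dJ .
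$$
The left side is at least $\gamma^C$, because $c_0$ is an absolute constant. We integrate in
$\varphi$ and sum over $x_0$. The annuli are disjoint, their number is comparable to
$\lambda\delta/q$, and the changes of variables cost $\Os(1)$. Thus, at the time $T_n$,
\begin{equation}\label{defect}
\gamma^C\le\|\tilde v-v\|_{\rm av}+\lambda^{-1}\|\nabla v\|_{\rm av}.
\end{equation}

Let $H$ be the maximum of $\|\nabla v\|_{\rm av}$ on $[s_*,s_1]$, and let $v_l$ be the mollification
of $v$ at the scale $l=(\delta/S)^{1/2}\asymp\kappa^{1/2}$. Then $\|v-v_l\|_{\rm av}\le ClH$. Since
$\nabla u=\Os(1)$, the second equation of \eqref{model} gives
$$
\|(\partial_s+u\cdot\nabla)v_l\|_{\rm av}=\Os(lH+\kappa H/l+1/S).
$$
The time interval has length $\Os(1)$, and $\nabla\cdot u=\OO(1/\lambda)$. Integration along particle
paths gives $\|\tilde v-v\|_{\rm av}=\Os(lH+1/S)$. Together with \eqref{defect}, this yields
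$H^2\ge\gamma^CS/\delta\ge S$.
\end{proof}

It remains to remove the artificial periodicity in $y$. We call a function \emph{negligible} on an
open set of values of $y$ if, on every compact subset, each of its derivatives in $(s,x,z)$ is
$\OO(e^{-c\delta^3\lambda})$ for some $c>0$.

\begin{lemma}\label{lem-local}
The functions $W-\bar W$, $\bar W^c-\bar W$ and $\bar W^c$, together with their stream functions,
are negligible for $|y|>\frac12$, $|y|<1$ and $|y|>2$, respectively.
\end{lemma}

\begin{proof}
Each function is a difference $W^1-W^2$ of solutions of \eqref{model}, where $u^1$, $v^1$ and
$\|W^2\|_{C^1}$ are $\Os(1)$. (In this proof superscripts label the two solutions.) At time $s_0$
the difference has the required size on the stated open set. Given a compact subset, choose a fixed
smooth $f(y)\ge0$ that is positive on it and supported in the open set. Take $f$ so small that the
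weight $\varpi=e^{\delta^3\lambda f}$ satisfies $\|\varpi(W^1-W^2)(s_0)\|_2\le\lambda$.

We have $|\varpi_x|\le C\delta^2\varpi$ and $\delta^2\ll1/L$. So the Poincar\'e inequality in $z$
gives $\|\varpi\psi\|_2+\|\varpi\nabla\psi\|_2=\Os(\|\varpi\mathcal D\psi\|_2)$. Write the difference
of the transport terms as $u^1\cdot\nabla(W^1-W^2)+(u^1-u^2)\cdot\nabla W^2$. By \eqref{small}, the
weighted $L^2$ energy estimate has growth rate $\Os(1)$. The total amplification is
$\exp\Os(\delta^5\lambda)$, whereas $\varpi\ge e^{c\delta^3\lambda}$ on the compact subset.
Interpolation with the polynomial bounds controls the derivatives.
\end{proof}

By Lemma \ref{lem-local}, the function $\bar W^c+W-\bar W$ agrees, up to negligible terms, with $W$
for $|y|<1$, with $\bar W^c$ for $|y|>\frac12$, and with zero for $|y|>2$. We cut off its stream
function and its swirl within $2<|y|<3$. On $|y|<3$ the difference $a-1/r$ is negligible. So
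\eqref{scaling} turns this function into a solution of the axisymmetric equations, up to negligible
errors.

We also localize $V$. Multiply $Ve_\theta$ by a cutoff that equals one near $r=1$ and is supported
in $(r_-,r_+)$. Evolve the result by the planar heat equation with diffusivity $\nu$, and cut it off
again near the walls. For $t\le\log\lambda$ the errors are $\OO(e^{-c/(\nu\log\lambda)})$, which is
negligible.

We have obtained a smooth divergence-free axisymmetric field $\bu^\app$ that vanishes near the walls.
The field $\mathbf f=\bu^\app_t+\bu^\app\cdot\nabla\bu^\app-\nu\Delta\bu^\app$ has negligible
components $f_\theta$ and $(\curl\mathbf f)_\theta$. Hence $\mathbf f+\nabla p$ is negligible for
$p=-\int_{r_-}^rf_r\,dr$. After a negligible change, $p$ is constant near each wall. In particular,
we may also extend $\bu^\app$ by zero to $(\R/4\Z)^3$, taking $r_\pm=1\pm\frac12$, and the extension
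has mean zero. The rest of the proof applies to both domains, and other cubic tori follow by scaling.

Let $\bu$ be the exact solution with viscosity $\nu$ and data $\bu^\app(0)$, and put
$\mathbf e=\bu-\bu^\app$. Write $\bu^\app=\bu'+\bu''$, where $\bu''$ is the part that comes from
$W-\bar W$. In the energy estimate for $\mathbf e$, we integrate by parts in the term containing
$\bu''$. The Gronwall exponent is then at most
$$
C\int\big(1+\|\nabla\bu'\|_\infty+\nu^{-1}\|\bu''\|_\infty^2\big)\,dt
=\Os(s_1)+\Os\Big(\int_{s_*}^{s_1}\frac s\delta\,ds\Big)=\Os(\delta^4\lambda),
$$
where Lemma \ref{lem-late} disposes of $\bu''$ for $s\le s_*$. This is $o(\delta^3\lambda)$.
Therefore $\sup\|\mathbf e\|_2^2$ and $\int\|\mathbf e\|_{H^1}^2dt$ are $\OO(e^{-c\delta^3\lambda})$.
As long as $\|\mathbf e\|_{H^1}\le1$, the standard $H^1$ estimate gives
$$
\frac d{dt}\|\curl\mathbf e\|_2^2\le\lambda^C\big(\|\mathbf e\|_{H^1}^2+\|\mathbf f+\nabla p\|_2^2\big).
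$$
So $\mathbf e$ stays exponentially small in $H^1$, and $\bu$ is smooth until $s=s_1$. Parabolic
regularity and interpolation show that $\mathbf e$ is also small in $L^\infty$, so $|\bu|\le C$.

At the time given by Proposition \ref{prop-mix}, we have $\nabla v=\Os(1)$ for $|y|\ge\frac34$. Thus
at least half of $\|\nabla v\|_{\rm av}^2$ comes from $|y|\le\frac34$. This region has physical volume
comparable to $\delta$, and \eqref{scaling} multiplies gradients by $s\asymp S$. Hence the enstrophy
at this time, and the size of the data, satisfy
$$
E(\bu)\ge c\,\delta S^3=c\,\delta^{16}\lambda^3,\qquad
K(\bu(0))+E(\bu(0))=\Os(s_0^2)\le\delta^{-7}.
$$

Finally, $\nu^{-1}\bu(\cdot,t/\nu)$ solves the equations with unit viscosity. Its data have size at
most $\E_L:=\nu^{-2}\delta^{-7}=\lambda^4\delta^{-9}$, and its speed is at most $C/\nu\le\E_L^{1/2}$.
Its enstrophy reaches
$$
c\,\delta^{14}\lambda^7\ge\delta^{30}\E_L^{7/4}
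$$
at a time $T_*\in[\nu,\nu\log\lambda]$, where $\nu=\delta^{-7/2}\E_L^{-1/2}$. Since
$\delta\asymp\lambda^{-1/p_2}$, we have $\delta^{30}\ge\E_L^{-8/p_2}$. Since $\gamma$ is continuous in
$L$, every large $\E$ satisfies $\E_L\le\E\le C\E_L$ for some $L$. Taking $p_2\ge\max\{20,10/\beta\}$
gives \eqref{lower}, and Theorem \ref{main} is proved.

\begin{remark}
The Burgers exponent survives in one component of the vorticity. By \eqref{meridional},
$\|\omega_\theta\|_2^2\le C\E^{3/2}(\log\E)^{1/2}$ for every axisymmetric solution of \eqref{NS}.
The jets of Lemma \ref{lem-base} attain this bound up to the factor $\E^{-\beta}$. All growth beyond
it is due to the stirring of the swirl.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AD} D. Albritton and N. De Nitti, Sharp bounds on enstrophy growth for viscous scalar
conservation laws, Nonlinearity {\bf 36} (2023); arXiv:2308.06586.

\bibitem{AP} D. Ayala and B. Protas, On maximum enstrophy growth in a hydrodynamic system,
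Physica D {\bf 240} (2011), 1553--1563.

\bibitem{BG} H. Brezis and T. Gallou\"et, Nonlinear Schr\"odinger evolution equations,
Nonlinear Anal. {\bf 4} (1980), 677--681.

\bibitem{Cairns} R. A. Cairns, The role of negative energy waves in some instabilities of parallel
flows, J. Fluid Mech. {\bf 92} (1979), 1--14.

\bibitem{Calz} E. Calzavarini, C. R. Doering, J. D. Gibbon, D. Lohse, A. Tanabe and F. Toschi,
Exponentially growing solutions in homogeneous Rayleigh--B\'enard convection,
Phys. Rev. E {\bf 73} (2006), 035301.

\bibitem{CJTW} Y. Cao, M. S. Jolly, E. S. Titi and J. P. Whitehead, Algebraic bounds on the
Rayleigh--B\'enard attractor, Nonlinearity {\bf 34} (2021); arXiv:1905.01399.

\bibitem{dCM} D. del-Castillo-Negrete and P. J. Morrison, Chaotic transport by Rossby waves in
shear flow, Phys. Fluids A {\bf 5} (1993), 948--965.

\bibitem{EE} Y. Elskens and D. F. Escande, Slowly pulsating separatrices sweep homoclinic tangles
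where islands must be small: an extension of classical adiabatic theory,
Nonlinearity {\bf 4} (1991), 615--667.

\bibitem{FT} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes
equations, J. Funct. Anal. {\bf 87} (1989), 359--369.

\bibitem{GX} J. Goodman and G. Xu, Parasitic instabilities in magnetized, differentially rotating
disks, Astrophys. J. {\bf 432} (1994), 213--223.

\bibitem{Grenier} E. Grenier, On the nonlinear instability of Euler and Prandtl equations,
Comm. Pure Appl. Math. {\bf 53} (2000), 1067--1091.

\bibitem{JY} I.-J. Jeong and T. Yoneda, Vortex stretching and enhanced dissipation for the
incompressible 3D Navier--Stokes equations, Math. Ann. {\bf 380} (2021); arXiv:2001.02333.

\bibitem{KYP} D. Kang, D. Yun and B. Protas, Maximum amplification of enstrophy in
three-dimensional Navier--Stokes flows, J. Fluid Mech. {\bf 893} (2020), A22.

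\bibitem{Lady} O. A. Ladyzhenskaya, {\em The Mathematical Theory of Viscous Incompressible Flow},
2nd ed., Gordon and Breach, New York, 1969.

\bibitem{LR} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with
smooth forcing, arXiv:2611.41379.

\bibitem{LD} L. Lu and C. R. Doering, Limits on enstrophy growth for solutions of the
three-dimensional Navier--Stokes equations, Indiana Univ. Math. J. {\bf 57} (2008), 2693--2727.

\bibitem{Luo} X. Luo, Sharp norm inflation for 3D Navier--Stokes equations in supercritical spaces,
arXiv:2504.08288.

\bibitem{Neish} A. I. Neishtadt, Persistence of stability loss for dynamical bifurcations I,
Differential Equations {\bf 23} (1987), 1385--1391.

\bibitem{Palasek} S. Palasek, Arbitrary norm growth in the 3D Navier--Stokes equations,
arXiv:2509.18595.

\bibitem{P} D. Pelinovsky, Sharp bounds on enstrophy growth in the viscous Burgers equation,
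Proc. R. Soc. A {\bf 468} (2012), 3636--3648.

\bibitem{Protas} B. Protas, Extreme flows: where physics meets mathematically rigorous bounds,
arXiv:2608.04859.

\bibitem{WD} J. P. Whitehead and C. R. Doering, Ultimate state of two-dimensional
Rayleigh--B\'enard convection between free-slip fixed-temperature boundaries,
Phys. Rev. Lett. {\bf 106} (2011), 244501.

\end{thebibliography}

\end{document}
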